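\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\keywords{Approximately convex functions, biconvex functions,
Hyers-Ulam stability, information complexity, rounds of communication}
\subjclass{Primary: 68Q11, 26B25; Secondary: 39B82, 94A17}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\IC}{IC}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}
\numberwithin{equation}{section}

\title[Approximately Biconvex Functions]
{Approximately Biconvex Functions and the Rate of Convergence of
Information Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let two players hold inputs from finite sets, the smaller of which has
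$m$ elements. We show that every protocol between them can be simulated
exactly in $O(m/\varepsilon+m(\log\log 3m)^2)$ rounds, at an additional
information cost of at most $\varepsilon$. Hence the $r$-round
information complexity of every function converges to its limit at the
rate $O(1/r)$. The previous bound, due to Braverman and Schneider, was
$(N/\varepsilon)^{O(N)}$ rounds, where $N$ is the number of input pairs.
We also show that $\Omega(m)$ rounds can be necessary for a fixed
$\varepsilon$. The upper bound comes from a stability theorem of
Hyers-Ulam type, applied to an extremal approximately biconvex function.
\end{abstract}

\maketitle

\section{Introduction}

We begin with the objects to be studied. Let $A$ and $B$ be finite sets
with $m=|A|$ and $2\le m\le|B|$. Alice holds $X\in A$ and Bob holds
$Y\in B$, where $(X,Y)$ has distribution $\mu$. Logarithms are natural,
and $\Lambda=\log\log 3m$.

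A \emph{protocol} $\pi$ is a finite rooted tree. Each inner node belongs
to one player, who selects a child at random with probabilities
depending on that player's input. Each leaf $t$ carries an output $o(t)$
from a finite set $O$. The number of \emph{rounds} is the depth of the
tree. If $\Pi$ is the leaf that is reached, then the internal and
external \emph{information costs} of $\pi$ are
$$
I(X;\Pi\mid Y)+I(Y;\Pi\mid X)\qquad\text{and}\qquad I(X,Y;\Pi).
$$
We fix either one and denote it by $\IC_\mu(\pi)$. Public coins are not
needed, since a player can send them at no information cost. A protocol
\emph{simulates} $\pi$ if, on every input $(a,b)$, its output has the
same distribution as the leaf reached by $\pi$.

The \emph{information complexity} $\IC_\mu(f)$ of a function $f$ on
$A\times B$ is the infimum of $\IC_\mu(\pi)$ over protocols that compute
$f$ without error. Restricting to $r$ rounds gives $\IC^r_\mu(f)$. How
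fast does $\IC^r_\mu(f)$ converge to $\IC_\mu(f)$? Braverman, Garg,
Pankratov and Weinstein \cite{BGPW} showed that for the AND of two bits,
with $\mu$ of full support, the difference is of order $r^{-2}$. For
general $f$, Braverman and Schneider \cite{BS} proved that
$(N/\varepsilon)^{O(N)}$ rounds bring the difference below
$\varepsilon$, where $N=|A||B|$. This showed that information complexity
is computable, but it left the true rate open. In particular, it did not
decide whether the number of rounds is polynomial in $N$ and
$1/\varepsilon$. We know of no later improvement.

In Section~2 we charge a fee for each message of Alice, and we identify
the optimal cost of a protocol as an extremal approximately biconvex
function. The model for this is the work of Dilworth, Howard and Roberts
\cite{DHR}. Their extremal approximately convex function on a simplex is
the least expected depth of a tree of splittings, and they compare it
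with entropy and use it to find the best constants in the theorem of
Hyers and Ulam \cite{HU}. Here the trees are protocols.

In Section~3 we prove the corresponding stability theorem: an
approximately biconvex function whose convexity is dominated by that of
negative entropy is close to a biconvex function.

In Section~4 we deduce that every protocol can be simulated in
$$
O\big(m/\varepsilon+m\Lambda^2\big)
$$
rounds with additional information cost at most $\varepsilon$. So the
number of rounds is indeed polynomial, and it does not depend on $\mu$
or on the larger input set. We then give a function which needs
$\Omega(m)$ rounds for a fixed $\varepsilon$. This determines the
dependence on $m$ up to the factor $\Lambda^2$. We do not determine the
best exponent of $1/\varepsilon$; it lies between $1/2$ and $1$.

For background on information complexity, and for its meaning as
amortized communication, see \cite{B,BR}. The description of the
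unbounded-round limit by separately convex or concave functions is due
to Ma and Ishwar \cite{MI}; see also \cite{AH,BGPW}. The smoothing in
Section~3 is modeled on Krylov's method for finite-difference
approximations of Bellman equations \cite{Kr}. We use the chain rule,
the concavity of mutual information in the input distribution, and
Pinsker's inequality $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$, all of which
are in \cite{CT}.

\section{Extremal Approximately Biconvex Functions}

A \emph{state} is a pair $z=(\alpha,\beta)\in\R_+^A\times\R_+^B$.
Vectors are multiplied coordinatewise, $\one$ is the vector of ones, and
$\one_S$ is the indicator of $S$ (we write $\one_a$ for $\one_{\{a\}}$).
Put
$$
Z_a(z)=\alpha(a)\sum_b\mu(a,b)\beta(b),\qquad Z(z)=\sum_aZ_a(z),\qquad
p_a(z)=\frac{Z_a(z)}{Z(z)}.
$$
Let $\mu_z(a,b)=\mu(a,b)\alpha(a)\beta(b)/Z(z)$. With entropies computed
under $\mu_z$, let $\Phi(z)$ be $Z(z)(H(X\mid Y)+H(Y\mid X))$ in the
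internal case and $Z(z)H(X,Y)$ in the external case. In both cases let
$$
\Psi(z)=Z(z)H(X)=Z(z)\log Z(z)-\sum_aZ_a(z)\log Z_a(z).
$$
When $Z(z)=0$ we take $p_a(z)$, $\Phi(z)$ and $\Psi(z)$ to be $0$.

Alice \emph{splits} $z$ into the states $(\alpha_i,\beta)$ if $\alpha$
is the finite sum of the $\alpha_i$. Splittings by Bob are defined in
the same way. A protocol $\sigma$ reaches a node $u$ on input $(a,b)$
with a probability of the form $\alpha_u(a)\beta_u(b)$. The root has
state $(\one,\one)$, and the owner of $u$ splits $(\alpha_u,\beta_u)$
into the states of the children of $u$. Conversely, every such tree of
splittings comes from a protocol. For $z=(\alpha,\beta)$ write
$z_u=(\alpha\alpha_u,\beta\beta_u)$. If the input has distribution
$\mu_z$, then $u$ is reached with probability $Z(z_u)/Z(z)$, and the
posterior distribution there is $\mu_{z_u}$. Therefore
\begin{equation}\label{eq:IC}
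Z(z)\IC_{\mu_z}(\sigma)=\Phi(z)-\sum_t\Phi(z_t),
\end{equation}
where, as always, $t$ runs over the leaves.

Let $c\ge0$. We call a real function $V$ on states
\emph{$c$-biconvex} if it is positively homogeneous of degree one in
each of $\alpha$ and $\beta$, and
$$
V(z)\le\sum_iV(z_i)+
\begin{cases}
cZ(z)&\text{when Alice splits $z$ into the $z_i$,}\\
0&\text{when Bob splits $z$ into the $z_i$.}
\end{cases}
$$
For $c=0$ this means that $V$ is homogeneous and convex in each
variable, and we then say that $V$ is \emph{biconvex}.

Fix a function $\ell\colon A\times B\times O\to\R$, and put
$$
\ell_o(z)=\sum_{a,b}\ell(a,b,o)\alpha(a)\beta(b),\qquad
h(z)=\min_o\ell_o(z)-\Phi(z).
$$
For a protocol $\sigma$ define
$$
J_\sigma(z)=\sum_t\big(\ell_{o(t)}(z_t)-\Phi(z_t)\big),\qquad
N_\sigma(z)=\sum_{u\text{ belongs to Alice}}Z(z_u).
$$
Thus $N_\sigma(z)/Z(z)$ is the expected number of messages of Alice
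under $\mu_z$. If $P_\sigma(o\mid a,b)$ is the distribution of the
output, then \eqref{eq:IC} gives
\begin{equation}\label{eq:J}
J_\sigma(z)=\sum_{a,b,o}\ell(a,b,o)\alpha(a)\beta(b)P_\sigma(o\mid a,b)
+Z(z)\IC_{\mu_z}(\sigma)-\Phi(z).
\end{equation}
In particular, the following infimum is finite:
\begin{equation}\label{eq:E}
E_c(z)=\inf_\sigma\big(J_\sigma(z)+cN_\sigma(z)\big).
\end{equation}

\begin{proposition}\label{prop:E}
$E_c$ is $c$-biconvex and $E_c\le h$.
\end{proposition}

\begin{proof}
Homogeneity is clear, and the protocols with no messages give
$E_c\le h$. Suppose that Alice splits $z=(\alpha,\beta)$ into
$z_i=(\alpha_i,\beta)$. Let her send $i$ with probability
$\alpha_i(a)/\alpha(a)$ (arbitrarily if $\alpha(a)=0$), and continue
with a protocol that is nearly optimal for $z_i$. This gives
$E_c(z)\le cZ(z)+\sum_iE_c(z_i)$. The same construction for Bob incurs
no fee.
\end{proof}

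\begin{theorem}\label{th:extremal}
$E_c$ is extremal: if $V$ is $c$-biconvex and $V\le h$, then $V\le E_c$.
\end{theorem}

\begin{proof}
Apply the defining inequality at every inner node of $\sigma$ and add.
We obtain $V(z)\le\sum_tV(z_t)+cN_\sigma(z)\le
J_\sigma(z)+cN_\sigma(z)$.
\end{proof}

\begin{proposition}\label{prop:concave}
$E_c+\Psi$ is a concave function of $\alpha$ for each fixed $\beta$.
\end{proposition}

\begin{proof}
It suffices to treat $J_\sigma+cN_\sigma+\Psi$ for a fixed $\sigma$.
The terms involving $\ell$ and $c$ are linear in $\alpha$. What remains
is
$$
\Psi(z)-\sum_t\Phi(z_t)=Z(z)I(X;Y,\Pi)-Z(z)H(Y\mid X,\Pi)
$$
in the internal case. In the external case $I(X;\Pi)$ replaces
$I(X;Y,\Pi)$. Under $\mu_z$, the distribution of $(Y,\Pi)$ given $X=a$
does not depend on $\alpha$, and the weights $Z_a(z)$ are linear in
$\alpha$. So the last term is linear in $\alpha$. The first term is the
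homogeneous extension of a concave function of the distribution of $X$,
and hence is concave.
\end{proof}

\section{A Stability Theorem of Hyers-Ulam Type}

\begin{theorem}\label{th:stability}
There is an absolute constant $C_0$ with the following property. Suppose
that $V$ is $c$-biconvex and that $V+\Psi$ is concave in $\alpha$. Then
there is a biconvex function $g$ such that, for all $0<\eta\le1$,
$$
g\le V\le g+\big(3\eta+C_0\,c\,m(\eta^{-1}+\Lambda)\big)Z.
$$
\end{theorem}

We shall smooth $V$ by multiplying each coordinate of $\alpha$ by a
random factor. Coordinates of small posterior probability receive more
noise, and very small ones are split off altogether. Fix $V$ and $\eta$,
and put
$$
L=\Big\lceil2\log_2\frac{2\log 3m}{\eta}\Big\rceil,\qquad
\theta_k=\frac{2^{-k}}m,\qquad s_k^2=\min\{1,2^{k/2}\eta\}.
$$
Note that $L=O(\eta^{-1}+\Lambda)$. Let $G=(G_a)_{a\in A}$ be a standard
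Gaussian vector. Given \emph{levels} $j\in\{0,\dots,L\}^A$, let
$S=S_j=\{a:j(a)<L\}$ and $s(a)=s_{j(a)}$, and define $\xi=\xi_j$ by
$$
\xi(a)=\exp\big(s(a)G_a-s(a)^2/2\big)\quad(a\in S),\qquad
\xi(a)=0\quad(a\notin S).
$$
Then $\E\,\xi(a)=1$ and $\E\,\xi(a)\log\xi(a)=s(a)^2/2$ for $a\in S$.
Put
\begin{equation}\label{eq:W}
W_j(\alpha,\beta)=\E\,V(\alpha\xi,\beta)
+\sum_{a\notin S}V(\alpha\one_a,\beta).
\end{equation}
The expectation exists. Indeed, for fixed $\beta$ the homogeneous
concave function $V+\Psi$ is $O(\|\alpha\|_1)$, and it is continuous on
the relative interior of each face of $\R^A_+$.

When $\beta$ is fixed we omit it from the notation, and we write
$$
\Gamma(\alpha)=\inf\Big\{\sum_iV(\alpha_i):\sum_i\alpha_i=\alpha\Big\},
\qquad \rho=V-\Gamma.
$$
Then $\Gamma$ is homogeneous and convex, and $0\le\rho\le cZ$.

\begin{lemma}\label{lem:W}
{\rm(i)} $V\le W_j+cZ$. Also $W_j\le W_{j'}+cZ$ if $j\le j'$
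coordinatewise.

{\rm(ii)} We have
$$
W_j\le V+Z\sum_{a\in S}\frac{s(a)^2}2\,p_a
+Z\sum_{a\notin S}p_a\log\frac e{p_a}.
$$
\end{lemma}

\begin{proof}
(i) Fix $\beta$, and define $\Gamma_j$ by \eqref{eq:W} with $\Gamma$ in
place of $V$. Since $Z$ is linear in $\alpha$, we have
$\Gamma_j\le W_j\le\Gamma_j+cZ$. Subadditivity and Jensen's inequality
give $\Gamma\le\Gamma_j$. They also give $\Gamma_j\le\Gamma_{j'}$,
because $\xi_{j'}$ is distributed as the product of
$\xi_j\one_{S_{j'}}$ and an independent vector whose coordinates have
mean one. Both assertions follow.

(ii) The function $U=V+\Psi$ is concave and homogeneous in $\alpha$, so
$$
\E\,U(\alpha\xi)+\sum_{a\notin S}U(\alpha\one_a)\le U(\alpha).
$$
As $\Psi(\alpha\one_a)=0$, this says that
$W_j(\alpha)\le V(\alpha)+\Psi(\alpha)-\E\,\Psi(\alpha\xi)$. Let
$Z_S=\sum_{a\in S}Z_a$. By the convexity of $x\log x$,
$$
\E\,\Psi(\alpha\xi)\ge Z_S\log Z_S
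-\sum_{a\in S}Z_a\big(\log Z_a+s(a)^2/2\big).
$$
Hence
$$
\Psi(\alpha)-\E\,\Psi(\alpha\xi)\le\sum_{a\in S}\frac{s(a)^2}2Z_a
+Z_S\log\frac Z{Z_S}+\sum_{a\notin S}Z_a\log\frac Z{Z_a}.
$$
Finally, $Z_S\log(Z/Z_S)\le Z-Z_S=\sum_{a\notin S}Z_a$.
\end{proof}

The next lemma shows that, after smoothing, a small splitting incurs
only a small part of the fee $c$. Let $\omega(x)=\min\{x^2,|x|\}$.

\begin{lemma}\label{lem:step}
Suppose that $p_a(z)>0$ for all $a\in S$, and that one of the players
splits $z$ into states $z_i$. Then
$$
W_j(z)\le\sum_iW_j(z_i)+10c\sum_iZ(z_i)\sum_{a\in S}
\frac1{s(a)^2}\,\omega\Big(\frac{p_a(z_i)}{p_a(z)}-1\Big).
$$
\end{lemma}

\begin{proof}
$W_j$ is subadditive in $\beta$, and it is linear in $\alpha$ if $S$ is
empty. So we may assume that Alice splits $z=(\alpha,\beta)$ into
$(\alpha_i,\beta)$ and that $S$ is nonempty. Write $Z=Z(z)$. Let
$F(\alpha)=\E\,\rho(\alpha\xi)$. This function is homogeneous, it
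depends only on the coordinates in $S$, and $W_j-F$ is subadditive in
$\alpha$. It therefore suffices to prove the inequality for $F$.

For $v\in\R^S$ put
$$
\lambda(v)=\E\big[\rho(\alpha\xi)\langle G,v/s\rangle\big],\qquad
\Omega(v)=\sum_{a\in S}\frac{\omega(v(a))}{s(a)^2}.
$$
We claim that, whenever all $v(a)\ge-1$,
\begin{equation}\label{eq:taylor}
F(\alpha(\one+v))\ge F(\alpha)+\lambda(v)-10cZ\,\Omega(v).
\end{equation}
For $a\in S$ and $w\in\R^S$ we have
$\E[\xi(a)|\langle G,w\rangle|]=\E|\langle G,w\rangle+s(a)w(a)|
\le2\|w\|_2$. Since $0\le\rho(\alpha\xi)\le c\sum_aZ_a(z)\xi(a)$, it
follows that
\begin{equation}\label{eq:rho}
0\le F(\alpha)\le cZ,\qquad
\E\big[\rho(\alpha\xi)|\langle G,w\rangle|\big]\le2cZ\|w\|_2.
\end{equation}

Suppose first that all $|v(a)|\le1/2$, and let
$w(a)=\log(1+v(a))/s(a)$. Multiplying $\xi$ by $\one+v$ amounts to
replacing $G$ by $G+w$. Using $e^x\ge1+x$ and $\rho\ge0$, we get
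\begin{align*}
F(\alpha(\one+v))
&=\E\big[\rho(\alpha\xi)\exp(\langle G,w\rangle-\|w\|_2^2/2)\big]\\
&\ge F(\alpha)+\lambda(v)-cZ\big(\|w\|_2^2/2+2\|v/s-w\|_2\big).
\end{align*}
For $|x|\le1/2$ we have $|\log(1+x)|\le2|x|$ and
$0\le x-\log(1+x)\le x^2$. As $s(a)\le1$, this gives
$\|w\|_2^2\le4\Omega(v)$ and $\|v/s-w\|_2\le\Omega(v)$, and
\eqref{eq:taylor} follows.

Suppose next that some $|v(a)|>1/2$. Then $\Omega(v)\ge1/4$. Treating
the coordinates with $|v(a)|>1$ separately from the others, we find that
$\|v/s\|_2\le\Omega(v)+\sqrt{\Omega(v)}\le3\Omega(v)$. By
\eqref{eq:rho},
$$
F(\alpha)+\lambda(v)\le cZ(1+2\|v/s\|_2)\le10cZ\,\Omega(v).
$$
Since $F\ge0$, the claim holds in this case too.

If $Z(z_i)=0$, then $\alpha_i$ vanishes on $S$ and $F(\alpha_i)=0$. For
the other $i$, let $v_i(a)=p_a(z_i)/p_a(z)-1$. On $S$ we have
$\alpha_i=(Z(z_i)/Z)\,\alpha(\one+v_i)$, and $\sum_iZ(z_i)v_i=0$.
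Multiply \eqref{eq:taylor} for $v_i$ by $Z(z_i)/Z$ and add. The terms
$\lambda(v_i)$ cancel by linearity, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stability}]
We show that, for every state $z$ and every protocol $\sigma$,
\begin{equation}\label{eq:goal}
V(z)\le\sum_tV(z_t)+\big(3\eta+C_0\,c\,m(\eta^{-1}+\Lambda)\big)Z(z).
\end{equation}
Then $g(z)=\inf_\sigma\sum_tV(z_t)$ is finite and satisfies the required
inequalities, and it is biconvex by the argument of
Proposition~\ref{prop:E}. If $Z(z)=0$, then \eqref{eq:goal} follows
directly from $c$-biconvexity. So assume that $Z(z)=1$.

For a node $u$, let $j_u(a)$ be the largest $k\in\{1,\dots,L\}$ such
that $p_a(z_v)\le\theta_k$ for some node $v$ on the path from the root
to $u$, endpoints included. Let $j_u(a)=0$ if there is no such $k$.
Along a path the vector $j_u$ is nondecreasing, and so it changes at
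most $mL$ times. If $j_u(a)=k<L$, then $p_a(z_u)>\theta_{k+1}$.

Run $\sigma$ on an input with distribution $\mu_z$, so that $u$ is
visited with probability $Z(z_u)$. Let $u_0,u_1,\dots$ be the nodes
visited, the sequence being constant once it reaches the leaf $\Pi$.
Then $P_a(n)=p_a(z_{u_n})$ is a martingale. Write $P_a=p_a(z_\Pi)$.

Apply Lemma~\ref{lem:W}(i) at the root and wherever the levels change,
Lemma~\ref{lem:step} at each inner node, and Lemma~\ref{lem:W}(ii) at
each leaf. The result is
\begin{equation}\label{eq:sum}
V(z)\le\sum_tV(z_t)+c(1+mL)+10c\sum_{k<L}\frac{D_k}{s_k^2}+R_1+R_2,
\end{equation}
where
\begin{align*}
D_k&=\sum_a\E\sum_{n:\,j_{u_n}(a)=k}
\omega\Big(\frac{P_a(n+1)}{P_a(n)}-1\Big),\\
R_1&=\sum_a\sum_{k<L}\frac{s_k^2}2\,\E\big[P_a;\,j_\Pi(a)=k\big],\qquad
R_2=\sum_a\E\Big[P_a\log\frac e{P_a};\,j_\Pi(a)=L\Big].
\end{align*}

To estimate $D_k$, let $\theta=\theta_{k+1}$. For $p>\theta$ and
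$p'\ge0$ put $x=(p'-p)/(p+\theta)$. Then $x>-1$ and $|p'/p-1|\le2|x|$.
Since $\omega(x)\le4(x-\log(1+x))$ for $x>-1$, we have
$$
\omega(p'/p-1)\le4\omega(x)
\le16\big(x+\log(p+\theta)-\log(p'+\theta)\big).
$$
Take $p=P_a(n)$ and $p'=P_a(n+1)$. The terms $x$ have conditional mean
zero. The times at which $a$ has level $k$ form an interval. If this
interval begins at $n_0$, then the logarithms telescope to at most
$\log(1+P_a(n_0)/\theta)\le P_a(n_0)/\theta$. For $k\ge1$ we have
$P_a(n_0)\le\theta_k=2\theta$. For $k=0$ we have $n_0=0$ and
$\sum_aP_a(0)/\theta=2m$. In either case $D_k\le32m$. Also
$$
\sum_{k<L}s_k^{-2}\le\sum_{k<L}\big(1+2^{-k/2}\eta^{-1}\big)
\le L+4\eta^{-1}.
$$
So the terms of \eqref{eq:sum} that involve $c$ add up to
$O(cm(\eta^{-1}+\Lambda))$.

Optional stopping gives $\E[P_a;\,j_\Pi(a)\ge k]\le\theta_k$ for
$k\ge1$. Since also $\sum_aP_a=1$, we obtain
$$
R_1\le\frac\eta2\sum_{k\ge0}2^{-k/2}\le2\eta.
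$$
The function $x\log(e/x)$ is concave and increasing on $[0,1]$, and
$1+L\log2\le2\cdot2^{L/2}$. Hence
$$
R_2\le m\theta_L\log\frac e{\theta_L}=2^{-L}\log(em2^L)
\le2\cdot2^{-L/2}\log3m\le\eta.
$$
This proves \eqref{eq:goal}.
\end{proof}

\section{The Number of Rounds in Information Complexity}

Let $E^{(r)}(z)$ be the infimum of $J_\sigma(z)$ over protocols in which
Alice speaks at most $r$ times on every path. Let $d(r)$ be the least
number $d\ge0$ such that $E^{(r)}\le E_0+dZ$ at all states.

\begin{proposition}\label{prop:rounds}
For $0<\varepsilon\le1$ there is an integer
$r=O(m(\varepsilon^{-1}+\Lambda^2))$, depending only on $m$ and
$\varepsilon$, such that $d(r)\le\varepsilon$ for every choice of $B$,
$\mu$, $O$ and $\ell$.
\end{proposition}

\begin{proof}
Any protocol $\sigma$ can be replaced by one in which Alice sends her
input and Bob then samples and sends the leaf of $\sigma$. This leaves
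$P_\sigma$ unchanged. Under any input distribution, the new information
cost is at most $H(X)+I(Y;\Pi\mid X)$, which exceeds the old one by at
most $\log m$. By \eqref{eq:J}, $d(1)\le\log m$. In particular
$E^{(r)}=E_0$ wherever $Z=0$.

Let $0<\eta\le1$, $M=m(\eta^{-1}+\Lambda)$ and $c=\eta/M$. By
Propositions~\ref{prop:E} and~\ref{prop:concave},
Theorem~\ref{th:stability} applies to $V=E_c$. The biconvex function $g$
which it provides satisfies $g\le E_c\le h$, so $g\le E_0$ by
Theorem~\ref{th:extremal}. Put $K=C_0+4$. It follows that, if $Z(z)>0$,
there is a protocol $\sigma$ with
$$
J_\sigma(z)+cN_\sigma(z)\le E_0(z)+K\eta Z(z).
$$
Since $J_\sigma\ge E_0$, we have $N_\sigma(z)\le KMZ(z)$.

Consider the nodes $u$ at which Alice is about to speak for the
$(k+1)$st time. By Markov's inequality, their weights $Z(z_u)$ add up to
at most $KMZ(z)/k$. The subtree at such a node contributes at least
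$E_0(z_u)$ to $J_\sigma(z)$. Replacing it by a protocol that is nearly
optimal for $E^{(r)}(z_u)$ gives
\begin{equation}\label{eq:rec}
d(k+r)\le K\eta+\frac{KM}k\,d(r).
\end{equation}

Let $\varepsilon_i=2^{-i}\log m$ and $r_0=1$. For $i\ge1$, use
\eqref{eq:rec} with $\eta=\min\{1,\varepsilon_i/(2K)\}$ and
$k=\lceil4KM\rceil$, and put $r_i=r_{i-1}+k$. By induction,
$$
d(r_i)\le\varepsilon_i/2+\varepsilon_{i-1}/4=\varepsilon_i,\qquad
r_i-r_{i-1}=O\big(m(1+\varepsilon_i^{-1}+\Lambda)\big).
$$
The first $i$ with $\varepsilon_i\le\varepsilon$ is
$O(1+\Lambda+\log\varepsilon^{-1})$. For this $i$,
$$
r_i=O\Big(m\big(\varepsilon^{-1}
+(1+\Lambda)(1+\Lambda+\log\varepsilon^{-1})\big)\Big)
=O\big(m(\varepsilon^{-1}+\Lambda^2)\big),
$$
because $(\log\varepsilon^{-1})^2\le\varepsilon^{-1}$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\mathcal K_r$ be the set of pairs $(P_\sigma,\IC_\mu(\sigma))$,
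where $\sigma$ has outputs in $O$ and Alice speaks at most $r$ times on
every path. Then $\mathcal K_r$ is convex and compact, and each of its
points is attained in $2r+1$ rounds.
\end{lemma}

\begin{proof}
After merging consecutive messages of Bob and inserting empty messages,
we may assume that there are $2r+1$ alternating messages, the first of
which is Bob's. He can include in it a coin that selects one of two
protocols. So $\mathcal K_r$ is convex.

Let $u$ be a node of Alice. To each child $v$ of $u$ associate the
vector
$$
\Big(\alpha_v,\ \sum_{t\text{ below }v}\Phi(\alpha_t,\beta_t),\
\sum_{t\text{ below }v}\alpha_t\otimes\beta_t\otimes\one_{o(t)}\Big).
$$
It lies in a space of dimension at most $q=|B|+1+|A||B||O|$. By
Carath\'eodory's theorem for cones, the sum of these vectors is also a
combination of at most $q$ of them, with coefficients $\lambda_v>0$.
Delete the other children, and multiply $\alpha_w$ by $\lambda_v$ for
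every node $w$ in the subtree of $v$. This is again a tree of
splittings. By homogeneity and \eqref{eq:IC}, it has the same $P_\sigma$
and the same information cost. Bob's nodes are treated likewise. Working
downward from the root, we reduce to a fixed $q$-ary tree. Its
transition probabilities and outputs range over a compact set, on which
$(P_\sigma,\IC_\mu(\sigma))$ is continuous.
\end{proof}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, for every $\mu$ and every
$0<\varepsilon\le1$, each protocol $\pi$ is simulated by a protocol
$\sigma$ which has at most
$$
Cm\big(\varepsilon^{-1}+(\log\log3m)^2\big)
$$
rounds and satisfies $\IC_\mu(\sigma)\le\IC_\mu(\pi)+\varepsilon$.
\end{theorem}

\begin{proof}
Let $O$ be the set of leaves of $\pi$, each leaf being its own output.
Take $r$ from Proposition~\ref{prop:rounds}. By
Lemma~\ref{lem:compact}, it is enough to show that $\mathcal K_r$ meets
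the closed ray $\{(P_\pi,y):y\le\IC_\mu(\pi)+\varepsilon\}$. If it does
not, then strict separation gives $\ell$ and $\lambda\ge0$ with
$$
\min_{(P,y)\in\mathcal K_r}\big(\langle\ell,P\rangle+\lambda y\big)
>\langle\ell,P_\pi\rangle+\lambda(\IC_\mu(\pi)+\varepsilon).
$$
By compactness this remains true when $\lambda$ is increased slightly.
So we may assume that $\lambda>0$ and then, after rescaling $\ell$, that
$\lambda=1$. At $z=(\one,\one)$, where $Z(z)=1$, formula \eqref{eq:J}
now gives
$$
E^{(r)}(z)>J_\pi(z)+\varepsilon\ge E_0(z)+\varepsilon.
$$
This contradicts $d(r)\le\varepsilon$.
\end{proof}

A protocol that simulates $\pi$ can compute whatever $\pi$ computes. So
the choice $\varepsilon=2Cm/r$ gives the rate of convergence.

\begin{corollary}
For every function $f$ on $A\times B$, every $\mu$, and every
$r\ge2Cm(1+\Lambda^2)$,
$$
0\le\IC^r_\mu(f)-\IC_\mu(f)\le\frac{2Cm}r.
$$
\end{corollary}

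The factor $m$ cannot be removed, even for functions and product
distributions. Kushilevitz \cite{Ku} showed that perfectly private
computation can require a number of rounds exponential in the length of
the inputs. The next theorem has a similar conclusion when a fixed
amount of leakage is allowed.

\begin{theorem}\label{th:lower}
For each $m\ge9$ there are sets $A$ and $B$ with $m=|A|\le|B|$, a
product distribution $\mu$, and a function $f$ such that
$$
\IC^r_\mu(f)\ge\IC_\mu(f)+\frac1{512}\qquad\text{whenever }
r<\frac{m-1}{16}.
$$
\end{theorem}

\begin{proof}
Let $n=m-1$, $T=\lceil n/4\rceil+1$, $A=\{0,\dots,n\}$ and
$B=\{1,\dots,n\}^T$. Let $X$ equal $0$ with probability $1/2$ and each
other value with probability $1/(2n)$. Let $Y=(Y_1,\dots,Y_T)$ be
uniform and independent of $X$. If $a$ first occurs in the list $b$ at
position $\tau$, put $f(a,b)=(b_1,\dots,b_\tau,\mathrm{hit})$. If it
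does not occur, put $f(a,b)=(b,\mathrm{miss})$. Write $F=f(X,Y)$.

Since $\mu$ is a product, the internal and external costs agree. For a
protocol that computes $f$ they equal
$$
I(X,Y;\Pi)=H(F)+I(X;\Pi\mid F)+I(Y;\Pi\mid X,F).
$$
Suppose that Bob reads out his list and Alice says after each entry
whether to stop. Then the transcript is equivalent to $F$, so
$\IC_\mu(f)=H(F)$. Now take any protocol computing $f$ for which
\begin{equation}\label{eq:leak}
I(X;\Pi\mid F)+I(Y;\Pi\mid X,F)\le\varepsilon=1/512.
\end{equation}
We show that, given $X=0$, Alice speaks at least $n/16$ times on
average.

Write $\PP_0$ and $\E_0$ for probability and expectation given $X=0$.
For a node $u$ with $\alpha_u(0)>0$, let $D(u)$ be the set of $a\ge1$
such that $\alpha_v(a)\le\alpha_v(0)/2$ for some $v$ on the path from
the root to $u$, endpoints included. This set is empty at the root and
grows only when Alice speaks. Given $X=0$, we have $\alpha_\Pi(Y_k)=0$
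for every $k$, because $f(Y_k,Y)\ne f(0,Y)$. So there is a first node
$u_k$ on the path to $\Pi$ with $Y_1,\dots,Y_k\in D(u_k)$. The number of
messages of Alice is at least
\begin{equation}\label{eq:count}
\#\{1\le k<T:Y_{k+1}\notin D(u_k)\}.
\end{equation}

First we prove that
\begin{equation}\label{eq:D}
\E_0|D(\Pi)|\le T+n\sqrt{8\varepsilon}.
\end{equation}
Fix $b$. For $a\in A$ not occurring in $b$, let $Q_a$ be the
distribution of $\Pi$ on input $(a,b)$. Let $K_a$ be its
Kullback-Leibler divergence from the distribution of $\Pi$ given
$F=(b,\mathrm{miss})$. For such $a\ge1$, let $\mathcal E_a$ be the event
that the path meets a node $v$ with $\alpha_v(0)>0$ and
$\alpha_v(a)\le\alpha_v(0)/2$, and let $q_a=Q_0(\mathcal E_a)$. Summing
over the first such nodes gives $Q_a(\mathcal E_a)\le q_a/2$. By
Pinsker's inequality,
$$
q_a/2\le\sqrt{K_0/2}+\sqrt{K_a/2}\le\sqrt{K_0+K_a}.
$$
Averaging over $b$, and summing over the $a\ge1$ that do not occur in
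$b$, we get
$$
\varepsilon\ge I(X;\Pi\mid F)
=\E_b\Big(\frac{K_0}2+\sum_a\frac{K_a}{2n}\Big)
\ge\frac1{8n}\,\E_b\sum_aq_a^2.
$$
The Cauchy-Schwarz inequality now gives \eqref{eq:D}.

Next let $Y_{\le k}=(Y_1,\dots,Y_k)$ and
$I_k=I(Y_{k+1};u_k\mid Y_{\le k},X=0)$. We prove that
\begin{equation}\label{eq:I}
\sum_{k=1}^{T-1}I_k\le4n\varepsilon.
\end{equation}
Fix a value $y$ of $Y_{\le k}$. For a node $u$ of Bob, let $\Delta(u)$
be the mutual information between $Y_{k+1}$ and his message at $u$,
given that $Y_{\le k}=y$ and that $u$ is reached. Conditioning also on
$X=a$ does not alter it, as $\mu$ is a product. Given $X$ and the
current node, a message of Alice is independent of $Y$. The chain rule
therefore gives
$$
I(Y_{k+1};\Pi\mid X=a,Y_{\le k}=y)=\sum_u\PP(u\mid a,y)\Delta(u).
$$
In the same way, $I(Y_{k+1};u_k\mid X=0,Y_{\le k}=y)$ is the sum of
$\PP(u\mid0,y)\Delta(u)$ over those nodes $u$ of Bob for which
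$\alpha_u(0)>0$ and some entry $a$ of $y$ is not in $D(u)$. For that
entry, $\PP(u\mid0,y)\le2\PP(u\mid a,y)$. Consequently
$$
I_k\le2\,\E_y\sum_{a\in\{y_1,\dots,y_k\}}
I(Y_{k+1};\Pi\mid X=a,Y_{\le k}=y).
$$
By the chain rule for the entries of $Y$ that follow the hit, the right
sides add up, over $1\le k<T$, to exactly $4n\,I(Y;\Pi\mid X,F)$. So
\eqref{eq:I} follows from \eqref{eq:leak}.

Since $Y_{k+1}$ is uniform and independent of $Y_{\le k}$, Pinsker's
inequality gives
$$
\PP_0\big(Y_{k+1}\in D(u_k)\big)\le\frac{\E_0|D(\Pi)|}n+\sqrt{I_k/2}.
$$
By \eqref{eq:D} and \eqref{eq:I}, the average of the right side over
$1\le k<T$ is at most
$$
\frac Tn+\sqrt{8\varepsilon}+\sqrt{\frac{2n\varepsilon}{T-1}}
\le\frac12+\frac18+\frac18.
$$
Hence the expectation of \eqref{eq:count} is at least
$(T-1)/4\ge n/16$.
\end{proof}

\begin{remarks}
1. For fixed $\varepsilon<1/512$, Theorems~\ref{th:main}
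and~\ref{th:lower} place the worst-case number of rounds between
constant multiples of $m$ and $m(\log\log3m)^2$. In
Theorem~\ref{th:lower} the set $B$ is exponentially larger than $A$. We
do not know whether a positive power of $|A||B|$ is ever needed for
fixed $\varepsilon$.

2. Simulation preserves the distribution of the output on every input.
So the Corollary also holds for relations, for sampling problems, and
for computation with a prescribed probability of error, with no increase
in that probability.

3. For computation without error, the pruning in
Lemma~\ref{lem:compact} need only preserve the first two components of
the vectors, since no new input can reach a leaf after pruning. Each
message then takes at most $|B|+1$ values. Thus $\IC_\mu(f)$ is
approximated within $\varepsilon$ by protocols that exchange
$O(m(\varepsilon^{-1}+\Lambda^2)\log|B|)$ bits.

4. By \cite{BGPW}, the rate $1/r$ in the Corollary cannot be improved
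beyond $1/r^2$. Whether every function attains the rate $1/r^2$ is not
decided here.
\end{remarks}

\end{document}
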